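# Entire solutions of Fisher–KPP equations in periodic media: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all entire solutions of Fisher–KPP equations with space-time periodic coefficients, in every dimension. Under the classical condition $f_u\le f_u|_{u=0}$, the solutions $0\le u<1$ correspond, by an order-preserving homeomorphism, to the finite measures on an explicit compact set of Floquet exponents. Critical exponents are included, and nothing is assumed about $u$ as $t\to-\infty$. This proves the periodic version of the Hamel–Nadirashvili conjecture and classifies the transition waves in each direction. For homogeneous equations, it extends the recent theorem of Guo, Wang and Zhou to non-concave reactions.

## 1. Introduction

### 1.1 Setting

Consider

$$u_t=\nabla\cdot(A(t,x)\nabla u)+b(t,x)\cdot\nabla u+f(t,x,u),\qquad (t,x)\in\mathbb R\times\mathbb R^N. \tag{1.1}$$

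All coefficients are $\mathbb Z^{1+N}$-periodic in $(t,x)$. The matrix $A$ is symmetric and positive definite, and $A,b\in C^{1,\alpha}$ for some $\alpha\in(0,1)$. The function $f$ is uniformly Hölder in $(t,x)$ and uniformly Lipschitz in $u\in[0,1]$. It vanishes at $u=0,1$ and is positive for $0<u<1$. We assume the KPP condition

$$0\le G(t,x,u):=r(t,x)u-f(t,x,u)\le C_0u^{1+\alpha},$$

where $r$ is periodic and Hölder continuous. Thus (1.1) reads

$$Pu=-G(t,x,u),\qquad P:=\partial_t-\nabla\cdot(A\nabla\,\cdot\,)-b\cdot\nabla-r.$$

Let $\mathcal E$ be the set of entire solutions with $0\le u\le1$ and $u\not\equiv1$, with the topology of locally uniform convergence. The problem is to describe $\mathcal E$.

### 1.2 Previous results

**Homogeneous media.** Consider $u_t=\Delta u+f(u)$ with $f$ concave and $C^2$. Hamel and Nadirashvili [HN] constructed entire solutions by mixing planar fronts according to a measure. They proved that their family contains every solution such that

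$$\sup_{|x|\le c|t|}u(t,x)\to0\quad\text{as }t\to-\infty,\quad\text{for some }c>2\sqrt{f'(0)}. \tag{1.2}$$

They conjectured that the family is dense among all entire solutions.

Guo, Wang and Zhou [GWZ] proved this conjecture in 2026, for the same equations. They also represented the purely critical solutions by measures on the sphere. Their proof uses concavity, Li–Yau estimates and a radially symmetric solution.

For non-concave KPP reactions, Zlatoš [Z] constructed solutions from measures. Alwan, Han, Lin, Tao and Zlatoš [AHLTZ] pointed out that it was unknown whether these are the only solutions, even under (1.2).

**Periodic media.** Pulsating fronts exist [BH, NRX, N1], and their uniqueness and stability were studied by Hamel and Roques [HRq]. For time-independent linearizations, Zlatoš [Z] constructed entire solutions from measures on exponents satisfying a pointwise gradient condition. As he notes, that set of exponents may be empty. I know of no classification of entire solutions in periodic media, even for $N=1$ or under an analogue of (1.2).

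### 1.3 Results

For each $\lambda\in\mathbb R^N$, the equation $PE=0$ has a unique solution of the form

$$E_\lambda(t,x)=e^{k(\lambda)t-\lambda\cdot x}p_\lambda(t,x),\qquad p_\lambda>0\text{ periodic},\quad p_\lambda(0,0)=1.$$

Set

$$H(\lambda)=k(\lambda)-\lambda\cdot\nabla k(\lambda),\qquad K=\{\lambda:H(\lambda)\ge0\}.$$

The set $K$ is compact. For $u_t=\Delta u+f(u)$ with $f'(0)=1$, we have $H=1-|\lambda|^2$, so $K$ is the closed unit ball.

Let $\mathcal M(K)$ be the finite nonnegative measures on $K$, with the weak topology. For $\nu\in\mathcal M(K)$, put

$$v_\nu=\int_K E_\lambda\,d\nu(\lambda).$$

For uniqueness we use either of the following hypotheses.

* **(U1)** $G$ is nondecreasing in $u$; that is, $f_u\le r$. This holds if $f$ is concave in $u$, or if $f/u$ is nonincreasing.
* **(U2)** The equation does not depend on $t$, $k>0$ on $K$, and $G$ is nondecreasing in $u$ on $[0,\delta]$ and on $[1-\delta,1]$ for some $\delta>0$.

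In (U2), the condition $k>0$ is automatic if $b=0$, since $k$ is then even and convex with $k(0)>0$.

**Theorem 1.** *There is a map $u\mapsto\nu_u$ from $\mathcal E$ to $\mathcal M(K)$, called the trace and given by (4.3), with the following properties.*

**(a)** *It is continuous, proper and onto, and $\nu_u=0$ if and only if $u\equiv0$. For $(n,j)\in\mathbb Z^{1+N}$, the trace of $u(\cdot+n,\cdot+j)$ is $e^{nk(\lambda)-\lambda\cdot j}\nu_u$.*

**(b)** *There are nondecreasing functions $h_\pm:(0,\infty)\to(0,1)$, tending to $0$ at $0$ and to $1$ at $\infty$, such that*

$$h_-(v_{\nu_u})\le u\le h_+(v_{\nu_u})\quad\text{on }\mathbb R^{1+N},\quad\text{for every }u\in\mathcal E\setminus\{0\}.$$

**(c)** *Under (U1) or (U2), $u_1\le u_2$ if and only if $\nu_{u_1}\le\nu_{u_2}$. Hence the trace is a homeomorphism from $\mathcal E$ onto $\mathcal M(K)$.*

Parts (a) and (b) need neither (U1) nor (U2). I do not claim injectivity without one of them.

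In the corollaries, assume (U1) or (U2), and write $u_\nu$ for the solution with trace $\nu$.

**Corollary 2 (Hamel–Nadirashvili conjecture in periodic media).** *For $\lambda\in K$ and $m>0$,*

$$u_{m\delta_\lambda}(t,x)=U_\lambda(\lambda\cdot x-k(\lambda)t-\log m,\ t,\ x).$$

*Here $U_\lambda(z,t,x)$ is continuous, periodic in $(t,x)$, and decreases from $1$ to $0$ in $z$. Thus $u_{m\delta_\lambda}$ is a pulsating front if $\lambda\ne0$, and is periodic in $x$ if $\lambda=0$.*

*For distinct $\lambda_1,\dots,\lambda_n$, the solution with trace $\sum m_i\delta_{\lambda_i}$ is the least entire solution above all the $u_{m_i\delta_{\lambda_i}}$. Every entire solution $0\le u\le1$ is a $C^{1,2}_{\rm loc}$ limit of such finite superpositions.*

Fix a unit vector $e$. An entire solution is a *transition wave in direction $e$* if, for some function $X(t)$, it tends uniformly to $1$ as $x\cdot e-X(t)\to-\infty$ and to $0$ as $x\cdot e-X(t)\to+\infty$. Let $c(\mu)=k(\mu e)/\mu$, and let $\mu_*$ be its unique minimizer on $(0,\infty)$.

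**Corollary 3.** *The solution $u_\nu$ is a transition wave in direction $e$ if and only if $\nu\ne0$ and*

$$\operatorname{supp}\nu\subset\{\mu e:0<\mu\le\mu_*\}.$$

*In that case, let $\mu_-$ be the largest and $\mu_+$ the smallest value of $\mu$ in the support. One can choose $X$ Lipschitz so that, as $t\to\pm\infty$,*

$$\frac{X(t)}t\to c(\mu_\pm),\qquad \sup_x\big|u_\nu(t,x)-U_{\mu_\pm e}\big(\mu_\pm(x\cdot e-X(t)),t,x\big)\big|\to0.$$

*If the two speeds agree, the wave is a pulsating front. This includes the minimal speed.*

For the homogeneous concave equation on the line, Hamel and Rossi [HRs] proved these asymptotics for non-critical waves and conjectured them for all waves.

Theorem 1 is also new for homogeneous equations. There (U2) holds for every KPP reaction $f\in C^{1,\alpha}$ with $f'\le f'(0)$ near $0$, whatever its shape elsewhere. Remark 7.1 answers the question in [AHLTZ] for these reactions.

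### 1.4 Method

The starting point is the principle of Nadin and Rossi [NR]. Time-global exponential solutions of the linearized equation produce nonlinear waves, and convexity in the exponent determines which exponents are admissible. We use their two-exponent subsolution to prove surjectivity.

The main step is to reverse this principle. We take the exponential solutions of the *adjoint* equation and let their exponent depend on the ray, through $\nabla k(\lambda)=x/t$. Testing an arbitrary nonlinear solution against them recovers its measure.

In the variables $s=1/|t|$ and $\xi=x/t$, the problem resembles a Dirichlet heat equation in a bounded convex domain. The measure $\nu_u$ is its initial trace, and critical fronts correspond to mass on the boundary.

For the heat equation, this change of variables is the Appell transform [W]. Comparing a KPP equation with a moving Dirichlet problem through multiscale expansions is an idea used in [HNRR]. The treatment of (U2) uses the sliding method of Berestycki and Nirenberg.

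## 2. Adjoint test functions

We use the comparison principle, Schauder estimates, Kato's inequality for positive parts, and the following standard facts [A, L].

* The set $\mathcal E\cup\{1\}$ is compact. Two ordered entire solutions that touch are equal.
* (Harnack) For each $R>1$, entire solutions satisfy $u(t',x')\le C_Ru(t,x)$ whenever $R^{-1}\le t-t'\le R$ and $|x-x'|\le R$.
* Over one unit of time, the fundamental solution of $P$ is at least $c_R>0$ at distances at most $R$.

Let

$$Q=-P^*=\partial_t+A:D^2+\tilde b\cdot\nabla+\tilde r,\qquad \tilde b=\nabla\cdot A-b,\quad \tilde r=r-\nabla\cdot b.$$

If $\Psi$ has compact support in $x$, then

$$\frac d{dt}\int w\Psi\,dx=\int(wQ\Psi+\Psi Pw)\,dx. \tag{2.1}$$

The principal eigenvalue $k(\lambda)$ is simple, and there is a positive periodic $\psi_\lambda$ such that $Q(e^{\lambda\cdot x-k(\lambda)t}\psi_\lambda)=0$; see [N2]. By perturbation of a simple eigenvalue, $k$, $p_\lambda$ and $\psi_\lambda$ are smooth in $\lambda$, the latter two with values in $C^{1,2}$.

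**Lemma 2.1.** *We have $k(0)>0$, $k(\lambda)\ge c|\lambda|^2-C|\lambda|$, and $D^2k>0$.*

*Proof.* Evaluate the equation for $p_\lambda$ at a minimum point. Since $\min r>0$, this gives the first two claims.

Let primes denote derivatives in $\lambda$ along a unit vector $e$. The operator $\mathcal A=E_\lambda^{-1}P(E_\lambda\,\cdot)$ has no zero-order term. It annihilates $y=E_\lambda'/E_\lambda$ and $E_\lambda''/E_\lambda$. Hence

$$\mathcal A(\log p_\lambda)''=2A\nabla y\cdot\nabla y-k''.$$

If $k''\le0$, the periodic function $(\log p_\lambda)''$ is a supersolution, so it is constant. Then $\nabla y\equiv0$. This is impossible, because $y+e\cdot x$ is periodic in $x$. ∎

Thus $\lambda\mapsto\xi=\nabla k(\lambda)$ is a diffeomorphism of $\mathbb R^N$. **We use it to identify $\lambda$ with $\xi$.** As a function of $\xi$, $-H$ is the Legendre transform of $k$, so

$$\nabla_\xi H=-\lambda,\qquad D^2_\xi H=-S,\qquad S:=(D^2k)^{-1}.$$

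The maximum of $H$ is $k(0)>0$, attained at $\lambda=0$. Therefore $\Omega=\{\xi:H>0\}$ is bounded, smooth and convex, and $\overline\Omega$ corresponds to $K$.

Integration by parts on the torus shows that $\int_{[0,1]^N}p_\lambda\psi_\lambda\,dx$ does not depend on $t$. We normalize $\psi_\lambda$ by

$$(2\pi)^{N/2}(\det D^2k)^{1/2}\int_{[0,1]^N}p_\lambda\psi_\lambda\,dx=1. \tag{2.2}$$

For $t<0$, set

$$s=\frac1{|t|},\quad \xi=\frac xt,\quad \rho=|t|H(\xi),\quad \Gamma_0=|t|^{-N/2}e^\rho,\quad \Gamma=\Gamma_0\,\psi_{\lambda(\xi)}(t,x).$$

Then $\nabla_x\rho=\lambda$ and $\rho_t=-k(\lambda)$. For fixed $(n,j)\in\mathbb Z^{1+N}$ and bounded $\xi$, translation by $(n,j)$ changes $\xi$ by $O(s)$, and

$$\Gamma(t-n,x-j)=\Gamma(t,x)\,e^{nk(\lambda)-\lambda\cdot j}(1+O(s)). \tag{2.3}$$

We use two boundary-layer widths:

$$\varepsilon=s^{3/4},\qquad \ell=s^{2/3},\qquad\text{so that}\quad s\ll\varepsilon\ll\ell\ll\sqrt s.$$

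Throughout, $s\le s_*$, where $s_*$ is small and depends only on the equation. Put $t_*=-1/s_*$. We write $O(s^\infty)$ for a quantity that is $O(s^m)$ for every $m$. Define

$$\langle w,g\rangle_s=\int_{\{H(x/t)\ge-\varepsilon\}}w(t,x)\,\Gamma(t,x)\,g(s,x/t)\,dx.$$

For a function $\phi(s,\xi)$ on $\{H\ge-2\varepsilon\}$, put

$$[\phi]_i=|\nabla_\xi^i\phi|+|\nabla_\xi^{i-2}\partial_s\phi|,$$

omitting the second term when $i<2$. All our test functions satisfy $[\phi]_i\le Cs^{-4}$ for $i\le4$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. With $\Phi(t,x)=\phi(s,\xi)$, define

$$T\phi=\chi(H/\varepsilon)\,\Gamma_0\Big[\Big(\psi+\frac{S_{ij}\psi_{ij}}{2t}\Big)\Phi+\psi_i\,\partial_i\Phi+\frac12\psi_{ij}\,\partial_{ij}\Phi\Big].$$

Here the subscripts $i,j$ on $\psi$ and $k$ denote $\lambda$-derivatives, evaluated at $\lambda(\xi)$. We write $\partial_i=\partial_{x_i}$ and sum over repeated indices.

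On the strip $-2\varepsilon\le H\le-\varepsilon$ we have $e^\rho\le e^{-s^{-1/4}}$. This strip therefore contributes $O(s^\infty)$ to the integral of $T\phi$ or $QT\phi$ against any bounded function.

**Lemma 2.2.** *Set*

$$\mathcal L=\partial_s+\tfrac12k_{ij}\partial_{\xi_i}\partial_{\xi_j},\qquad \mathcal R\phi=[\phi]_0+[\phi]_1+s[\phi]_2+s[\phi]_3+s^2[\phi]_4.$$

*Then*

$$T\phi=\chi(H/\varepsilon)\,\Gamma\,\big(\phi+O(s[\phi]_0+s[\phi]_1+s^2[\phi]_2)\big), \tag{2.4}$$

$$QT\phi=s^2\,\Gamma\,\big(\mathcal L\phi+O(\mathcal R\phi)\big)\quad\text{on }\{H\ge-\varepsilon\}. \tag{2.5}$$

*Proof.* Formula (2.4) follows from $\nabla_x^m\Phi=(-s)^m\nabla_\xi^m\phi$.

For fixed $\lambda$, let $Q^\lambda=e^{-\lambda\cdot x+kt}Q\,e^{\lambda\cdot x-kt}$. Its $\lambda$-derivatives are

$$Q_i=2(A\nabla)_i+(2A\lambda+\tilde b-\xi)_i,\qquad Q_{ij}=2A_{ij}-k_{ij}.$$

Differentiating $Q^\lambda\psi=0$ gives

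$$Q^\lambda\psi_i+Q_i\psi=0,\qquad Q^\lambda\psi_{ij}+Q_i\psi_j+Q_j\psi_i+Q_{ij}\psi=0. \tag{2.6}$$

Let $Y(\lambda;t,x)$ be periodic in $(t,x)$ and smooth in $\lambda$, with $\lambda$-derivatives $Y_j$. Evaluate it at $\lambda=\lambda(x/t)$. Put $\mathcal D=\partial_t+\xi\cdot\nabla_x$. We have

$$\partial_i\lambda_j=\frac{S_{ij}}t,\qquad \partial_t\lambda_j=-\frac{S_{ij}\xi_i}t,\qquad \tfrac12S_{ij}Q_{ij}=A:S-\frac N2.$$

For any $F(t,x)$, the product rule therefore gives

$$\begin{aligned}\Gamma_0^{-1}Q(\Gamma_0YF)={}&F\Big[Q^\lambda Y+\frac{S_{ij}}t\big(Q_iY_j+\tfrac12Q_{ij}Y\big)\Big]+Y\,\mathcal DF\\&+(Q_iY)\,\partial_iF+YA_{ij}\partial_{ij}F+O(s^2|F|+s|\nabla F|).\end{aligned}$$

Apply this to the pairs

$$(Y,F)=(\psi,\Phi),\quad(\tfrac12S_{ij}\psi_{ij},\Phi/t),\quad(\psi_j,\partial_j\Phi),\quad(\tfrac12\psi_{ij},\partial_{ij}\Phi),$$

and add the results. By (2.6), the leading coefficients of $\Phi/t$ and $\partial_i\Phi$ vanish, and that of $\partial_{ij}\Phi$ is $\frac12k_{ij}\psi$. The sum is therefore

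$$\psi\,(\mathcal D\Phi+\tfrac12k_{ij}\partial_{ij}\Phi)=s^2\psi\,\mathcal L\phi,$$

with an error bounded by a constant times

$$s^2|\Phi|+s\big(|\nabla\Phi|+|\mathcal D\Phi|+|\nabla^2\Phi|\big)+|\mathcal D\nabla\Phi|+|\nabla^3\Phi|+|\mathcal D\nabla^2\Phi|+|\nabla^4\Phi|.$$

Since $\mathcal D=s^2\partial_s$ at fixed $\xi$, this error is $O(s^2\mathcal R\phi)$. ∎

For functions of $s$ and $H$ only,

$$\mathcal LF(s,H)=F_s+\sigma F_{HH}-\tfrac N2F_H,\qquad \sigma=\tfrac12k_{ij}\lambda_i\lambda_j. \tag{2.7}$$

Near $\partial\Omega$ we have $\sigma\ge c>0$.

## 3. A priori estimates

For $w\ge0$, define the weighted mass

$$M_w(s)=\langle w,H_++\ell\rangle_s.$$

A *linear subsolution* is a bounded continuous $w\ge0$ satisfying $Pw\le0$ weakly. The constants in Lemmas 3.1–3.3 depend only on the equation and on an upper bound for $w$.

### 3.1 Two barriers

Choose $\gamma$ so that $2\gamma\sigma\ge3$ near $\partial\Omega$. Put

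$$F(\zeta)=e^{-\gamma\zeta^2},\qquad B=F(H/\sqrt s),\qquad \phi^+=H+\ell B,\qquad \phi^-=H-\varepsilon B.$$

For $\beta\in\{2/3,3/4\}$, formula (2.7) gives

$$\mathcal L(s^\beta B)=s^{\beta-1}\big(\beta F-\tfrac12\zeta F'+\sigma F''-\tfrac N2\sqrt s\,F'\big),\qquad \zeta=H/\sqrt s.$$

The bracket is bounded. It is at most $-1$ when $|\zeta|\le c_0$, for a small $c_0>0$.

Also $\mathcal LH=-N/2$ and $[s^\beta B]_i\le Cs^{\beta-i/2}$. Hence $\mathcal R\phi^\pm=O(1)$ and

$$T\phi^\pm=\chi(H/\varepsilon)\,\Gamma\,(\phi^\pm+O(s)).$$

Lemma 2.2 now gives two conclusions.

* On $-\varepsilon\le H\le c_0\sqrt s$, we have $QT\phi^+\le0\le QT\phi^-$.
* On $H\ge c_0\sqrt s$, we have $|QT\phi^\pm|\le Cs^{5/3}\Gamma\le Cs^{7/6}T\phi^\pm$.

Set $\Psi^+=T\phi^+\ge0$ and $\Psi^-=(T\phi^-)_+$. On $\{H\ge-\varepsilon\}$,

$$\Psi^+\asymp\Gamma\,(H_++\ell),\qquad Q\Psi^+\le C|t|^{-7/6}\Psi^+. \tag{3.1}$$

The function $\Psi^-$ vanishes where $H\le\varepsilon/2$. By Kato's inequality,

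$$Q\Psi^-\ge-C|t|^{-7/6}\Psi^-\quad\text{weakly}. \tag{3.2}$$

**Lemma 3.1 (forward bound).** *Let $w$ be a linear subsolution, and put $J_w(t)=\int w\Psi^+dx$. Then*

$$J_w'\le C|t|^{-7/6}J_w+O(s^\infty). \tag{3.3}$$

*Consequently, $M_w(s_2)\le C(M_w(s_1)+s_2)$ for $s_1\le s_2\le s_*$.*

*Proof.* Inequality (3.3) follows from (2.1) and (3.1). The quantities $J_w$ and $M_w$ are comparable up to $O(s^\infty)$. Since $|t|^{-7/6}$ is integrable at $-\infty$, Gronwall's inequality gives the last claim. ∎

### 3.2 The boundary layer

**Lemma 3.2.** *Let $w$ be a linear subsolution for $0<s\le s_1$, and suppose that*

$$m:=\sup_{s\le s_1}\langle w,H\mathbf 1_{H\ge2\varepsilon}\rangle_s<\infty.$$

*Then $M_w(s_1)\le C(m+s_1)$.*

*Proof.* Let $\Theta(\zeta)=1+e^{-\zeta^2/4}$, so that $\Theta''\le-c$ on $[-1,1]$. Take $\phi=\ell\,\Theta(H/\ell)$. Then $T\phi\ge0$, and on $\{H\ge-\varepsilon\}$,

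$$T\phi\asymp\ell\,\Gamma,\qquad \mathcal L\phi=\ell^{-1}\sigma\Theta''+O(s^{-1/3}),\qquad \mathcal R\phi=O(s^{-1/3}).$$

Put $Z(s)=\int wT\phi\,dx$. Since $s^{-1/3}\ll\ell^{-1}$, formulas (2.1) and (2.5) give

$$\begin{aligned}\frac{dZ}{ds}&\le-c\,\ell^{-1}\langle w,\mathbf 1_{H\le\ell}\rangle_s+C\ell^{-1}\langle w,\mathbf 1_{H>\ell}\rangle_s+O(s^\infty)\\&\le-c_1s^{-4/3}\big(Z-C_1(m+s_1)\big).\end{aligned}$$

The second line uses $\langle w,\mathbf 1_{H>\ell}\rangle_s\le m/\ell$.

Suppose that $Z(s_1)>C_1(m+s_1)$. Integrating backwards gives $Z(s)\ge c'\exp(3c_1s^{-1/3})$ for some $c'>0$. On the other hand, splitting the integral at $H=2\varepsilon$ and using the boundedness of $w$ gives

$$Z(s)\le C\big(m/\varepsilon+s^{-N/2}\exp(2s^{-1/4})\big).$$

These bounds are incompatible as $s\to0$. Hence $Z(s_1)\le C_1(m+s_1)$. Finally, $M_w\le m+CZ$. ∎

**Lemma 3.3.** *If $w$ is a linear subsolution on $\mathbb R^{1+N}$ and $\langle w,H_+\rangle_s\to0$ as $s\to0$, then $w\equiv0$.*

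*Proof.* Lemma 3.2 gives $M_w(s)\to0$. By (2.3), the same holds for every lattice translate $\tilde w$ of $w$. Lemma 3.1 then gives $M_{\tilde w}(s)\le Cs$, with $C$ independent of the translate.

Fix a time $t_0$ and a unit cube. Translate them by lattice vectors so that the time $t$ tends to $-\infty$ and the cube stays within bounded distance of $t\nabla k(0)$. On the translated cube, $\Gamma H\ge c|t|^{-N/2}e^{k(0)|t|}$. Hence the integral of $w(t_0,\cdot)$ over the original cube is zero. ∎

### 3.3 Every entire solution has bounded mass

**Proposition 3.4.** *Uniformly for $u$ in compact subsets of $\mathcal E$,*

$$\langle u,H_+\rangle_s\le C,\qquad \langle u,1\rangle_s\le Cs^{-2/3},\qquad u=O(s^\infty)\ \text{ on }\{H\ge2\varepsilon\}. \tag{3.4}$$

*Proof.* **Step 1: solutions with $u(0,0)$ small.** Let $I(t)=\int u\Psi^-dx$.

We have $B\le1$ everywhere, and $\varepsilon B=\varepsilon+O(s)$ for $|H|\le2\varepsilon$. Hence, for some constant $C_2$,

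$$\operatorname{supp}\Psi^-\subset\Sigma:=\{\rho\ge|t|^{1/4}-C_2\},\qquad \Psi^-\ge s\Gamma\ \text{ on }\Sigma':=\{\rho\ge|t|^{1/4}+C_2\}.$$

For bounded $\xi$, the function $\rho$ has bounded first derivatives, and its second derivatives are $O(s)$. Moreover, $|\nabla_x\rho|=|\lambda|\ge c$ where $H\le k(0)/2$.

It follows that for each $(t,x)\in\Sigma$ with $t\le t_*-1$, the slice of $\Sigma'$ at time $t+1$ contains a unit ball within bounded distance of $x$. Harnack's inequality gives

$$u(t,x)\le C|t|^{1+N/2}e^{-|t|^{1/4}}I(t+1)\quad\text{on }\Sigma. \tag{3.5}$$

Combine (2.1), (3.2), (3.5) and $G\le C_0u^{1+\alpha}$. For $t\le t_*-1$, we obtain

$$I'(t)\ge-C|t|^{-7/6}\big(1+I(t+1)^\alpha\big)I(t).$$

On $[t_*-1,t_*]$, Harnack's inequality gives $I\le Cu(0,0)$. If $I\le1$ on $[t+1,t_*]$, backward integration therefore gives $I\le C_3u(0,0)$ on $[t,t_*]$. The constant $C_3$ is independent of $t$ and $u$.

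Suppose that $u(0,0)<\delta_0:=1/C_3$. Induction over unit time intervals yields $I\le1$ on $(-\infty,t_*]$. Since $\Psi^-\ge\Gamma H/4$ on $\{H\ge2\varepsilon\}$, Lemma 3.2 bounds $M_u$. By (3.5), $u=O(s^\infty)$ on $\{H\ge\varepsilon\}$.

**Step 2: general solutions.** Every $u\in\mathcal E$ has infimum zero. Otherwise, comparison with the equation $y'=\min_{t,x}f(t,x,y)$, started at arbitrarily early times, would give $u\equiv1$.

By Harnack's inequality, $u(n,j)<\delta_0$ at some lattice point. A compact subset of $\mathcal E$ is thus covered by finitely many of the open sets $\{u:u(n,j)<\delta_0\}$. Apply Step 1 to the corresponding translates and use (2.3). ∎

## 4. The trace

The constants in (4.1)–(4.4) are uniform on compact subsets of $\mathcal E$.

We first bound the nonlinear term. Use (2.1) with $\Psi=T1$ on the time interval $[2t,t]$. Lemma 2.2 and (3.4) give

$$\int_{2t}^t\langle G(\cdot,u),1\rangle\,dt'\le C|t|^{2/3}.$$

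Where $|H|\le2\varepsilon$, we have $|H|+s\le3s^{3/4}$. Where $H\ge2\varepsilon$, we have $G\le O(s^\infty)u$. Summing over dyadic time intervals gives

$$\int_{-\infty}^{t_0}\langle G(\cdot,u),|H|+s\rangle\,dt\le Cs_0^{1/12},\qquad s_0=1/|t_0|. \tag{4.1}$$

Let $w$ be an element of $\mathcal E$, or a difference of two elements. Suppose that $|T\phi|\le C\Gamma(|H|+s)$. Then (2.1), (2.5) and (4.1) give, for $0<s_1<s_0$,

$$\left|\Big[\int wT\phi\,dx\Big]_{s=s_1}^{s=s_0}\right|\le C\int_0^{s_0}\big\langle|w|,|\mathcal L\phi|+\mathcal R\phi\big\rangle_s\,ds+Cs_0^{1/12}. \tag{4.2}$$

**Proposition 4.1.** *For every $u\in\mathcal E$, there is a measure $\nu_u\in\mathcal M(K)$ such that*

$$\int_K g\,d\nu_u=\lim_{t\to-\infty}\int_{\{x/t\in\Omega\}}u(t,x)\,\Gamma(t,x)\,(Hg)(x/t)\,dx\qquad\text{for all }g\in C(K). \tag{4.3}$$

*The map $u\mapsto\nu_u$ is continuous and proper, vanishes only at $u=0$, and obeys the translation rule of Theorem 1(a).*

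*Proof.* For smooth $g$, take $\phi=Hg$. Then $|\mathcal L\phi|+\mathcal R\phi\le C_g$. By (2.4) and (3.4),

$$\int uT\phi\,dx=\langle u,H_+g\rangle_s+O(s^{1/12}).$$

By (4.2) and (3.4), the limit in (4.3) exists, and

$$\Big|\langle u,H_+g\rangle_s-\lim_{s'\to0}\langle u,H_+g\rangle_{s'}\Big|\le C_gs^{1/12}. \tag{4.4}$$

The functionals $g\mapsto\langle u,H_+g\rangle_s$ are positive and uniformly bounded. They therefore converge on all of $C(K)$ to a measure $\nu_u$.

For fixed $s$, these functionals are continuous in $u$. The uniformity in (4.4) proves continuity of the trace.

The translation rule follows from (2.3), because the error for smooth $g$ is $O(s)\langle u,1\rangle_s\to0$. If $\nu_u=0$, Lemma 3.3 gives $u\equiv0$.

Finally, Lemma 3.2 gives $\limsup_{s\to0}M_u(s)\le C\nu_u(K)$. By Lemma 3.1,

$$M_u(s)\le C(\nu_u(K)+s),$$

where $C$ depends only on the equation. For the constant function $1$, however, $M_1(s)\to\infty$ as $s\to0$. Solutions with bounded $\nu_u(K)$ therefore cannot converge to $1$. Since $\mathcal E\cup\{1\}$ is compact, the trace is proper. ∎

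## 5. Comparison from the trace

The trace is only a weak limit. The next proposition shows that it nevertheless controls the solution pointwise.

**Proposition 5.1.** *Let $u_1,u_2\in\mathcal E$ satisfy $\nu_{u_1}\le\nu_{u_2}$. Suppose that $G(t,x,u_1)\ge G(t,x,u_2)$ wherever $u_1>u_2$. Then $u_1\le u_2$.*

*Proof.* The difference $w=u_1-u_2$ solves $(P+q)w=0$, where $q$ is bounded and $q\ge0$ on $\{w>0\}$. Thus $w_+$ is a linear subsolution. By Lemma 3.3, it suffices to prove that

$$\langle w_+,H_+\rangle_{s_0}\to0\quad\text{as }s_0\to0.$$

Choose $0\le\omega\in C_c^\infty((-1,1)^N)$ with $\sum_{j\in\mathbb Z^N}\omega(\cdot-j)=1$. Fix $R\ge1$ and put

$$\omega_j(x)=\omega(x/R-j),\qquad D_j=R(j+[-1,1]^N).$$

At time $t_0=-1/s_0$, let $\mathcal J$ be the set of $j$ for which $D_j/t_0\subset\Omega$. For $j\in\mathcal J$, set

$$m_j^\pm=\int w_\pm\,\Gamma H\,\omega_j\,dx.$$

On the remaining cubes, $H_+\le CRs_0$. By (3.4),

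$$\langle w_+,H_+\rangle_{s_0}\le\sum_{j\in\mathcal J}\min(m_j^+,m_j^-)+\sum_{j\in\mathcal J}(m_j^+-m_j^-)_++CRs_0^{1/3}. \tag{5.1}$$

Below, $o(1)$ refers to $s_0\to0$ with $R$ fixed. Constants without a subscript $R$ do not depend on $R$.

**Step 1: the first sum is $o(1)$.** We show that nearby positive and negative parts of $w$ cause a definite loss of mass.

On $[t_0,t_0+1]$, let $z^\pm$ solve $Pz^\pm=0$ with data $w_\pm(t_0,\cdot)$. The solutions of $(P+q_+)y=0$ with these data lie between $cz^\pm$ and $z^\pm$. Since $(P+q_+)w=q_-w\le0$, comparison gives $w\le z^+-cz^-$. Hence

$$z^+-w_+\ge\min(z^+,cz^-).$$

By the lower bound on the fundamental solution,

$$(z^+-w_+)(t_0+1,x)\ge c_R\min_\pm\int_{D_j}w_\pm(t_0,y)\,dy\qquad\text{for }x\in D_j.$$

For $j\in\mathcal J$, (3.1) and the Lipschitz bound on $\rho$ also give

$$\sup_{D_j}(\Gamma H)(t_0,\cdot)\le C_R\inf_{D_j}\Psi^+(t_0+1,\cdot).$$

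Sum over the cubes, which have bounded overlap, and apply (3.3) to $z^+$:

$$\begin{aligned}\sum_{j\in\mathcal J}\min(m_j^+,m_j^-)&\le C_R\big(J_{z^+}(t_0+1)-J_{w_+}(t_0+1)\big)\\&\le C_R\big(J_{w_+}(t_0)-J_{w_+}(t_0+1)\big)+o(1).\end{aligned}$$

By (3.4), $J_{w_+}$ is bounded. By (3.3), its derivative is bounded above by an integrable function. It therefore has a finite limit at $-\infty$, which proves Step 1.

**Step 2: the second sum is at most $C/R+o(1)$.** Define

$$\phi_0(\xi)=H(\xi)\sum_{j\in\mathcal J,\ m_j^+>m_j^-}\omega_j(t_0\xi).$$

The sum to be estimated equals $\langle w,\phi_0\rangle_{s_0}$. We have $\phi_0\in C_c^\infty(\Omega)$ and $0\le\phi_0\le H$ in $\Omega$. When $Rs_0\le1$,

$$|\nabla^i\phi_0|\le C_i(H+Rs_0)(Rs_0)^{-i}.$$

Solve the backward Dirichlet problem

$$\mathcal L\phi=0\ \text{ in }[0,s_0)\times\Omega,\qquad \phi=0\ \text{ on }\partial\Omega,\qquad \phi(s_0,\cdot)=\phi_0.$$

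The coefficients and the domain are smooth, and all compatibility conditions hold. Since $\mathcal LH<0$, comparison gives $0\le\phi\le H$.

Put $\tau=s_0-s+R^2s_0^2$. Rescaled interior and boundary Schauder estimates, on cylinders of radius $\sqrt\tau/2$, give

$$[\phi]_i\le C(|H|+\sqrt\tau)\,\tau^{-i/2},\qquad i\le4. \tag{5.2}$$

Indeed, $\phi\le C(H+\sqrt\tau)$ on such a cylinder. If the cylinder reaches $s_0$, then $\sqrt\tau\asymp Rs_0$, and the bounds on $\phi_0$ control the rescaled terminal data.

Next extend $\phi$ across $\partial\Omega$. In collar coordinates $(y,H)$, set

$$\phi(s,y,H)=\sum_{m=1}^5a_m\,\phi(s,y,-mH)\quad\text{for }H<0,$$

where $\sum_m a_m(-m)^i=1$ for $0\le i\le4$. The extension satisfies (5.2) and $|\phi|\le C|H|$.

It also satisfies $|\mathcal L\phi|\le C|H|/\tau$ outside $\Omega$. For $|H|\le\sqrt\tau$, this follows from $\mathcal L\phi=0$ on $\partial\Omega$ and (5.2) with $i\le3$. For $|H|>\sqrt\tau$, it follows from (5.2) with $i=2$.

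Since $s/\sqrt\tau\le1/R$, we obtain on $\{H\ge-\varepsilon\}$

$$|T\phi-\Gamma\phi|\le C\Gamma\,(|H|/R+s), \tag{5.3}$$

$$|\mathcal L\phi|\le C\varepsilon/\tau,\qquad \mathcal R\phi\le C(|H|+\sqrt\tau)(\tau^{-1/2}+s\tau^{-3/2}).$$

Thus (4.2) applies. By (3.4), its right-hand side is at most

$$C\int_0^{s_0}\Big(\frac{s^{1/12}}\tau+\tau^{-1/2}+s^{-2/3}+s\tau^{-3/2}\Big)ds+Cs_0^{1/12}\le\frac CR+o(1).$$

Here the first three terms integrate to $O(s_0^{1/12}|\log s_0|)$, and the last integrates to at most $2/R$.

It remains to evaluate the two endpoints in (4.2). At $s=s_0$, (5.3) and (3.4) give

$$\int wT\phi\,dx=\langle w,\phi_0\rangle_{s_0}+O(1/R)+o(1).$$

For fixed $s_0$, the quotient $g=\phi/H$ extends to a nonnegative continuous function on $[0,s_0]\times\overline\Omega$. By (2.4), (3.4) and (4.3),

$$\lim_{s\to0}\int wT\phi\,dx=\int_Kg(0,\cdot)\,d(\nu_{u_1}-\nu_{u_2})\le0.$$

This proves Step 2.

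Now (5.1) gives $\limsup_{s_0\to0}\langle w_+,H_+\rangle_{s_0}\le C/R$. Letting $R\to\infty$ completes the proof. ∎

## 6. Proof of Theorem 1

### Part (a)

Only surjectivity remains. The trace is continuous and proper, so its image is closed. It therefore suffices to realize the dense family

$$\nu=\sum_{i=1}^n m_iH(\lambda_i)\,\delta_{\lambda_i},\qquad m_i>0,\quad H(\lambda_i)>0,\quad \lambda_i\text{ distinct}.$$

We use the subsolution of [NR, §3.4]. Fix $m>0$ and $\lambda$ with $H(\lambda)>0$. The function $\theta\mapsto\theta k(\lambda)-k(\theta\lambda)$ vanishes at $\theta=1$ and has derivative $H(\lambda)$ there. Choose $\theta\in(1,1+\alpha]$ at which its value $\kappa$ is positive.

The function $Z=e^{\kappa t}E_{\theta\lambda}$ satisfies $PZ=\kappa Z$ and $Z\asymp E_\lambda^\theta$. Set

$$\underline u=(mE_\lambda-LZ)_+.$$

For large $L$, on $\{\underline u>0\}$ we have $mE_\lambda\le1$ and

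$$P\underline u=-L\kappa Z\le-C_0(mE_\lambda)^\theta\le-G(t,x,\underline u).$$

Thus $\underline u$ is a subsolution of (1.1).

Construct such a subsolution $\underline u_i$ for each pair $(m_i,\lambda_i)$. Solving Cauchy problems from times tending to $-\infty$ gives an entire solution with

$$\max_i\underline u_i\le u\le\min\Big(1,\sum_i m_iE_{\lambda_i}\Big). \tag{6.1}$$

Along $x=t\nabla k(0)$, the upper bound tends to zero as $t\to-\infty$, because $k(\lambda)-\lambda\cdot\nabla k(0)\ge k(0)>0$. Hence $u\in\mathcal E$.

To compute its trace, write

$$E_{\lambda_i}\Gamma=|t|^{-N/2}e^{-|t|\mathcal I(\xi)}p_{\lambda_i}\psi_{\lambda(\xi)},\qquad \mathcal I(\xi)=k(\lambda_i)-\lambda_i\cdot\xi-H(\xi).$$

The strictly convex function $\mathcal I$ has minimum zero at $\nabla k(\lambda_i)$, with Hessian $S$. In the variable $x$, this gives a Gaussian of width $|t|^{1/2}$, which averages the periodic factor. Laplace's method and (2.2) yield

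$$\langle E_{\lambda_i},H_+g\rangle_s\to H(\lambda_i)\,g(\lambda_i). \tag{6.2}$$

The upper bound in (6.1) therefore gives $\nu_u\le\nu$.

For $\xi$ near $\nabla k(\lambda_i)$, the function $E_{\lambda_i}$ is exponentially small, because $H(\lambda_i)>0$. There $\underline u_i=(1-o(1))m_iE_{\lambda_i}$. Hence $\nu_u\ge m_iH(\lambda_i)\delta_{\lambda_i}$ for each $i$, and so $\nu_u=\nu$.

### Part (b)

Let $u_n\in\mathcal E$ and $(t_n,x_n)\in[0,1]^{1+N}$. Compactness, the strong maximum principle and part (a) give

$$u_n(t_n,x_n)\to0\iff u_n\to0\iff\nu_{u_n}(K)\to0,$$

$$u_n(t_n,x_n)\to1\iff u_n\to1\iff\nu_{u_n}(K)\to\infty.$$

On this cell, $v_\nu\asymp\nu(K)$. Moreover, the map $u\mapsto v_{\nu_u}$ commutes with lattice translations. Thus, along arbitrary sequences of solutions and points, $u\to0$ exactly when $v_{\nu_u}\to0$, and $u\to1$ exactly when $v_{\nu_u}\to\infty$.

The required functions are therefore

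$$h_-(m)=\inf\{u(t,x):v_{\nu_u}(t,x)\ge m\},\qquad h_+(m)=\sup\{u(t,x):v_{\nu_u}(t,x)\le m\},$$

where both $u\in\mathcal E$ and $(t,x)$ vary.

### Part (c)

By (4.3), $u_1\le u_2$ implies $\nu_{u_1}\le\nu_{u_2}$. Under (U1), the converse is Proposition 5.1.

Now assume (U2) and $\nu_{u_1}\le\nu_{u_2}$. Put $\kappa=\min_Kk>0$ and $u^a(t,x)=u_1(t-a,x)$ for $a>0$. The equation is autonomous, so (2.3) and the translation rule hold for real time shifts. Hence

$$\nu_{u^a}\le e^{-\kappa a}\nu_{u_2}. \tag{6.3}$$

Let $\mathcal S=\{a>0:u^a\not\le u_2\}$. For each $a\in\mathcal S$, there is a point at which

$$u^a>u_2,\qquad u^a>\delta,\qquad u_2<1-\delta. \tag{6.4}$$

Otherwise, wherever $u^a>u_2$, both values would lie in $[0,\delta]$ or both in $[1-\delta,1]$. Proposition 5.1 would then give $u^a\le u_2$.

At a point satisfying (6.4), part (b) gives $v_{\nu_{u^a}}\ge c$ and $v_{\nu_{u_2}}\le C$. By (6.3), $\mathcal S$ is bounded.

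Suppose that $\mathcal S$ is nonempty, and let $a_*=\sup\mathcal S>0$. By continuity, $u^{a_*}\le u_2$. Take $a_n\in\mathcal S$ tending to $a_*$, and translate the corresponding points (6.4) into the unit cell by lattice vectors.

Along a subsequence, the translates of $u^{a_n}$ and $u_2$ converge to ordered entire solutions. These touch at a value in $[\delta,1-\delta]$, so they are the same solution $U\in\mathcal E\setminus\{0\}$.

Inequality (6.3) is preserved by common translations and by limits. Thus $\nu_U\le e^{-\kappa a_*}\nu_U$, which forces $\nu_U=0$. This is a contradiction. Hence $\mathcal S$ is empty, and letting $a\to0$ gives $u_1\le u_2$.

Under either hypothesis, the trace is a continuous proper bijection, and therefore a homeomorphism. ∎

## 7. Consequences

**Proof of Corollary 2.** Define

$$U_\lambda(z,t,x)=u_{m\delta_\lambda}(t,x),\qquad\text{where } m=e^{-z+\lambda\cdot x-k(\lambda)t}.$$

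Periodicity follows from the translation rule. Continuity and monotonicity follow from Theorem 1(c), and the limits in $z$ follow from Theorem 1(b).

For distinct $\lambda_i$, the least measure above all the $m_i\delta_{\lambda_i}$ is their sum. This proves the minimality statement.

Finite atomic measures are dense in $\mathcal M(K)$, so the corresponding solutions are dense in $\mathcal E$. The solution $1$ is obtained by letting the mass tend to infinity. Parabolic estimates upgrade the convergence to $C^{1,2}_{\rm loc}$. ∎

**Proof of Corollary 3.** For $\mu>0$,

$$c'(\mu)=-\frac{H(\mu e)}{\mu^2},\qquad \frac d{d\mu}H(\mu e)=-\mu\,e\cdot D^2k\,e<0.$$

Thus $K$ meets the ray in $\{\mu e:0\le\mu\le\mu_*\}$, and $c$ is strictly decreasing on $(0,\mu_*]$. Set $c(0)=+\infty$.

Let

$$V(t,x)=\int e^{k(\lambda)t-\lambda\cdot x}\,d\nu(\lambda),$$

so that $V\asymp v_\nu$. By Theorem 1(b), $u_\nu$ is a transition wave exactly when $V$ has the corresponding uniform limits $\infty$ and $0$.

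Suppose that $\lambda_0\in\operatorname{supp}\nu$ lies outside $[0,\infty)e$. There is a vector $y$ with $y\cdot e>0>y\cdot\lambda_0$. Then $V(0,Ry)\to\infty$ as $R\to\infty$, so $u_\nu$ is not a transition wave. An atom at $0$ also prevents $V\to0$.

We may therefore regard $\nu\ne0$ as a measure on $(0,\mu_*]$. For the moment we allow $\mu_+=0$. Define $X(t)$ by $V(t,X(t)e)=1$. Any position function of a transition wave differs from this one by a bounded amount. The measures

$$d\pi_t(\mu)=e^{\mu(c(\mu)t-X(t))}\,d\nu(\mu)$$

have mass one, and

$$V(t,x)=\int e^{-\mu(x\cdot e-X(t))}\,d\pi_t(\mu). \tag{7.1}$$

Let $t\to+\infty$. Every neighbourhood of $\mu_+$ contains a compact subset of $(0,\mu_*]$ with positive $\nu$-mass. Its $\pi_t$-mass is at most one, so

$$\liminf_{t\to+\infty} X(t)/t\ge c(\mu_+).$$

Since $c$ is strictly decreasing, it follows that $\pi_t\to\delta_{\mu_+}$.

If $\mu_+=0$, then (7.1) tends to $1$ at every fixed distance from $X(t)$. In that case $u_\nu$ is not a transition wave.

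If $\mu_+>0$, then (7.1) has the required uniform limits, and

$$X'(t)=\frac{\int k(\mu e)\,d\pi_t}{\int\mu\,d\pi_t}$$

is bounded. Also $\limsup_{t\to+\infty}X(t)/t\le c(\mu_+)$, since otherwise the mass of $\pi_t$ would tend to zero along a sequence. The same argument as $t\to-\infty$ gives $X(t)/t\to c(\mu_-)$ and $\pi_t\to\delta_{\mu_-}$.

For the profiles, the uniform limits allow us to consider only sequences with $t_n\to\pm\infty$ and $x_n\cdot e-X(t_n)\to y\in\mathbb R$. Translate $(t_n,x_n)$ into the unit cell, and assume that the translated points converge to $(t',x')$. The translated traces converge to $m\delta_{\mu_\pm e}$, where

$$m\,e^{k(\mu_\pm e)t'-\mu_\pm e\cdot x'}=e^{-\mu_\pm y}.$$

Theorem 1(c) gives $u_\nu(t_n,x_n)\to U_{\mu_\pm e}(\mu_\pm y,t',x')$, as required.

Finally, equal speeds force $\mu_-=\mu_+$, so $\nu$ is a point mass. ∎

**Remark 7.1 (non-concave homogeneous reactions).** Consider $u_t=\Delta u+f(u)$, where $f\in C^{1,\alpha}$ is a KPP reaction, $f'(0)=1$, and $f'\le1$ near $0$. Since $f'(1)\le0$, hypothesis (U2) holds.

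For a nonzero finite measure $\vartheta$ with compact support in the open unit ball, Zlatoš [Z] constructed a solution between $h(v_\vartheta)$ and $v_\vartheta$, where $h(0)=0$ and $h'(0)=1$. As $t\to-\infty$, $v_\vartheta\to0$ uniformly on $|x|\le2|t|$. The limit (6.2) is locally uniform in the exponent, so this solution has trace $(1-|\lambda|^2)\vartheta$.

Conversely, suppose that $0<u<1$ satisfies (1.2). If a unit vector $\lambda_0$ belonged to $\operatorname{supp}\nu_u$, then $v_{\nu_u}(t,ct\lambda_0)\to\infty$ as $t\to-\infty$. This contradicts (1.2) and Theorem 1(b). So $\nu_u$ has compact support in the open ball, and by Theorem 1(c), $u$ is one of Zlatoš's solutions.
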